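\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\RD}{\mathrm{RapDec}(R)}

\begin{document}

\title[The pinned multiparameter Falconer problem]{An improved threshold for the pinned multiparameter Falconer distance problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\R^d=\R^{d_1}\times\cdots\times\R^{d_\ell}$ with $d_{\min}=\min d_i\geq3$. We prove that a compact set $E\subset\R^d$ has a pinned multiparameter distance set of positive $\ell$-dimensional measure if its Hausdorff dimension exceeds $d-\frac{d_{\min}}2+\frac1{d_{\min}+3}$ for odd $d_{\min}$, or $d-\frac{d_{\min}}2+\frac1{d_{\min}+4}$ for even $d_{\min}$. This improves the theorem of Du, Ou and Zhang, in which the excess over the conjectured threshold is at least $\frac14$. For $\ell=1$ it improves the pinned distance theorem of Du, Ou, Ren and Zhang in every dimension $d\geq3$. The main tool is a multiscale $L^2$ estimate built on an incidence theorem for rich tubes.
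\end{abstract}

\maketitle

\section{Introduction}

Fix integers $\ell\geq1$ and $d_1,\dots,d_\ell\geq2$. Put $\vec d=(d_1,\dots,d_\ell)$, $d=\sum d_i$ and $d_{\min}=\min d_i$, and write points of $\R^d$ as $x=(x_1,\dots,x_\ell)$ with $x_i\in\R^{d_i}$. The multiparameter distance set of a compact set $E\subset\R^d$, pinned at $x$, is
\[
\Delta^{\vec d}_x(E)=\{(|x_1-y_1|,\dots,|x_\ell-y_\ell|):y\in E\}\subset\R^\ell .
\]
We ask which Hausdorff dimensions force this set to have positive measure for some $x\in E$.

For $\ell=1$ this is the pinned form of Falconer's problem \cite{Falc}. The unpinned conjecture, with threshold $\frac d2$, was recently proved by OpenAI \cite{OAI}; see also \cite{ILLLR}. The pinned conjecture is open. The best thresholds in the literature are $\frac54$ in the plane, due to Guth--Iosevich--Ou--Wang \cite{GIOW}, and $\frac d2+\frac14-\frac1{8d+4}$ for $d\geq3$, due to Du--Ou--Ren--Zhang \cite{DORZ}. Liu \cite{Liu26} and Gan--Liu--Wu \cite{GLW} went below $\frac54$ under assumptions on the packing dimension.

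The multiparameter problem was posed by Hambrook--Iosevich--Rice \cite{HIR}, who showed that no threshold below $d-\frac{d_{\min}}2$ is possible. Du--Ou--Zhang \cite{DOZ} obtained the pinned conclusion above $d-\frac{d_{\min}}2+\frac14$ for even $d_{\min}$, and above $d-\frac{d_{\min}}2+\frac14+\frac1{4d_{\min}}$ for odd $d_{\min}$. We reduce the gap between the necessary and the sufficient condition to less than $1/d_{\min}$.

\begin{theorem}\label{thm:main}
Let $\ell\geq1$, $d_i\geq2$, and let $E\subset\R^d$ be a compact set with
\[
\dim(E)>d-\frac{d_{\min}}2+
\begin{cases}
\frac1{d_{\min}+3},& d_{\min}\text{ odd},\\[2pt]
\frac1{d_{\min}+4},& d_{\min}\geq4\text{ even},\\[2pt]
\frac14,& d_{\min}=2.
\end{cases}
\]
Then $\Delta^{\vec d}_x(E)$ has positive $\ell$-dimensional Lebesgue measure for some $x\in E$.
\end{theorem}

For $d_{\min}=3,4,5,6$ the excess is $\frac16,\frac18,\frac18,\frac1{10}$. In \cite{DOZ} it is $\frac13,\frac14,\frac3{10},\frac14$, and in the one-parameter theorem of \cite{DORZ} it is $\frac3{14},\frac29,\frac5{22},\frac3{13}$. When $d_{\min}=2$ we only recover the result of \cite{DOZ}. We do not reach the conjectured threshold $d-\frac{d_{\min}}2$. Taking products with balls shows that this would imply the pinned Falconer conjecture in $\R^{d_{\min}}$.

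\subsection{Strategy and main difficulties}

A Littlewood--Paley decomposition reduces the theorem to an $L^1$ estimate at one frequency $R$ in one block $\R^n$. The slices of a Frostman measure need not be Frostman, but they obey a density bound at scale $1/R$, and this is all that we ask of them. As in \cite{GIOW,DOZ}, we discard a bad part in $L^1$ and treat the rest by Liu's $L^2$ identity \cite{Liu19}. Bad directions are removed at many scales, an idea taken from \cite{KS,Liu26,GLW}. As in \cite{GLW}, no decoupling is used.

Here is the new mechanism in its simplest setting. Let $\cE(\rho)$ be the mass of the pins in a typical ball of radius $\rho/R$, multiplied by $\rho^{-(n-1)/2}$. We enlarge the balls in steps. A step from $\rho$ to $\rho'$, \emph{of any length}, costs at most $\max_{[\rho,\rho']}\cE/\cE(\rho)$. This is a relative form of the classical stationary phase bound of \cite{Falc,Mat}. For a very short step, an incidence theorem lowers the cost to the power $\frac2{n+1}$ of this ratio. We take short steps while the running maximum of $\cE$ increases, and cross each remaining range of scales in one long step at no cost. The classical loss, about $R^{1/2}$, is thus raised to a power $O(1/n)$.

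The incidence theorem requires directions that do not concentrate near hyperplanes, and a Frostman measure need not provide them. We therefore work with boxes adapted to a minimal convex body carrying the measure. The dimension $n$ is then replaced by the number of directions in which these boxes are wide. After removing pairs of points that lie in a common heavy plate, this number is at least
\[
J(n)=\min\{n,\lfloor n/2\rfloor+2\}.
\]
The excess in Theorem \ref{thm:main} equals $1/(2J(d_{\min}))$.

\subsection{Structure of the paper and notations}

Section \ref{sec:outline} states the single-frequency estimate, and Section \ref{sec:sum} deduces the main theorem from it. The incidence theorem is proved in Section \ref{sec:inc}, and the single-frequency estimate in Sections \ref{sec:cells} and \ref{sec:L2}. Apart from standard facts we use two radial projection theorems, quoted as Theorems \ref{thm:ren} and \ref{thm:orp}.

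We write $e(t)=e^{2\pi it}$, and $\psi_R=R^n\psi(R\,\cdot)$ for a function $\psi$ on $\R^n$. A measure $\mu$ is $\alpha$-Frostman with constant $C_0$ if $\mu(B(x,r))\leq C_0r^\alpha$ for all $x,r$. Its mass is $|\mu|$. Pushforward under $y\mapsto(|x_i-y_i|)_{i\leq \ell}$, or under $y\mapsto|x-y|$ in a single block, is denoted by $d^x_*$. It is a contraction on $L^1$. For an affine plane $W\subset\R^n$, the \emph{plate} $W^\delta$ is the set of points of the unit ball within distance $\delta$ of $W$. The symbol $\RD$ denotes a quantity that is $O_N(R^{-N})$ for every $N$.

From Section \ref{sec:inc} on, all objects depend on a parameter $R$ tending to infinity along a sequence. Then $A\lessapprox B$ means $A\leq R^{o(1)}B$, uniformly in the points, planes and radii involved. A quantity is \emph{negligible} if it is $O(R^{-c})$ for some $c>0$. A nonnegative quantity that is not negligible is $\gtrapprox1$ along a subsequence. We often use the following \emph{diagonal remark}. If a set $\cA$ has measure $a\gtrapprox1$, and $\cB_\epsilon$ has negligible measure for each fixed $\epsilon>0$, then $\cB_\epsilon$ has measure $o(a)$ when $\epsilon$ tends to $0$ slowly enough with $R$.

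\section{Proof of Theorem \ref{thm:main}: outline}\label{sec:outline}

Put $b(n)=\frac n2-\frac1{2J(n)}$, so that the hypothesis of Theorem \ref{thm:main} reads $\dim(E)>d-b(d_{\min})$. Note that $0<b(n+1)-b(n)\leq1$. Let $\pi_i:\R^d\to\R^{d_i}$ be the coordinate projection. If a compactly supported measure $\mu$ is $(d-b)$-Frostman with $b<b(d_{\min})$, then $\pi_i\mu$ is Frostman with exponent
\begin{equation}\label{eq:alphai}
\alpha_i=d_i-b>\frac{d_i}2+\frac1{2J(d_i)}.
\end{equation}

\begin{theorem}\label{thm:ac}
Let $0<b<b(d_{\min})$, and let $\mu,\nu$ be $(d-b)$-Frostman measures supported in $B(0,\frac12)\subset\R^d$. Suppose that for each $i$ the measures $\pi_i\mu,\pi_i\nu$ have disjoint supports and $\pi_i\nu$ vanishes on all hyperplanes. Then $d^x_*\mu$ is absolutely continuous for $\nu$-almost every $x$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:ac}]
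We use induction on $d$. After scaling, $E\subset B(0,\frac12)$ supports a nonzero $(d-b)$-Frostman measure $\mu_0$ with $0<b<b(d_{\min})$.

Suppose that $\pi_i\mu_0$ charges a hyperplane $H$. Then $d_i\geq3$ by \eqref{eq:alphai}. The set $E\cap\pi_i^{-1}H$ has dimension at least $d-b$, and it lies in a product space in which $d_i$ is replaced by $d_i-1$. Since $b(n+1)-b(n)\leq1$, the induction hypothesis applies to it.

Otherwise no $\pi_i\mu_0$ has atoms, so the support of $\mu_0$ contains two points that differ in every block. Apply Theorem \ref{thm:ac} to the restrictions of $\mu_0$ to small balls around them. For some $x\in E$ we obtain a nonzero absolutely continuous measure on $\Delta_x^{\vec d}(E)$.
\end{proof}

Theorem \ref{thm:ac} rests on an estimate in one block. Fix
\[
n\geq2,\qquad J=J(n),\qquad k=J-1,\qquad \frac n2+\frac1{2J}<\alpha\leq n .
\]
Then $1\leq k\leq n-1$ and $\beta:=\alpha-k+1>0$. Fix also $C_0\geq1$ and a Schwartz function $\psi$ on $\R^n$ with $\widehat\psi$ supported in $\{\frac12\leq|\xi|\leq2\}$.

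Let $g=(g_z)$ be a measurable family of functions on $\R^n$, indexed by a probability space. Let $\mu$ be the measure with density $\int g_z\,dz$. A pair $(g,\nu)$ is \emph{admissible at scale $R$} if
\begin{itemize}
\item $0\leq g_z\leq C_0R^{n-\alpha}$ for all $z$;
\item $\mu$ and $\nu$ are $\alpha$-Frostman with constant $C_0$, and their supports lie in the unit ball at distance at least $1/C_0$ from each other.
\end{itemize}
Define
\[
I_R(g,\nu)=\iint\|d^x_*(\psi_R*g_z)\|_{L^1(\R)}\,dz\,d\nu(x).
\]
This is subadditive in each argument, and $I_R(g,\nu)\lesssim|\mu||\nu|$.

\begin{proposition}\label{prop:single}
There is $\gamma=\gamma(n,\alpha)\in(0,1)$ such that for every $\eta>0$ there are $c,C>0$ with the following property. If $R\geq2$, the pair $(g,\nu)$ is admissible at scale $R$, and
\begin{equation}\label{eq:H}
\min\{\mu(W^{R^{-\gamma}}),\nu(W^{R^{-\gamma}})\}\leq R^{-\eta}\quad\text{for every $k$-plane }W,
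\end{equation}
then $I_R(g,\nu)\leq CR^{-c}$.
\end{proposition}

\section{Step 1: removal of plates and proof of Theorem \ref{thm:ac}}\label{sec:sum}

In this section we assume Proposition \ref{prop:single}. All planes in $\R^n$ here have dimension $k$.

\begin{lemma}\label{lem:plates}
Let $\mu$ be $\alpha$-Frostman and $\delta\leq\varrho\leq1$. If $V^\delta\not\subset W^\varrho$, then $\mu(V^\delta\cap W^\delta)\lesssim(\delta/\varrho)^\beta$.
\end{lemma}

\begin{proof}
We may assume that $\varrho\geq10\delta$ and that the intersection is nonempty. Some affine function with unit gradient vanishes on $W$ and exceeds $\varrho$ at a point of $V^\delta$. It has size at most $\delta$ on the intersection, so its gradient along $V$ has length $\gtrsim\varrho$. The intersection therefore lies within $O(\delta/\varrho)$ of a $(k-1)$-plane. Cover it by $O((\delta/\varrho)^{1-k})$ balls of radius $\delta/\varrho$.
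\end{proof}

\begin{corollary}\label{cor:single}
There is $c>0$ such that all admissible pairs satisfy
\[
I_R(g,\nu)\lesssim R^{-c}+|\mu|\sup\{\nu(W^{R^{-\gamma/2}}):\mu(W^{R^{-\gamma/2}})>0\}.
\]
\end{corollary}

\begin{proof}
Let $R$ be large and $\delta=R^{-\gamma}$. Let $c_1$ be the exponent given by Proposition \ref{prop:single} for $\eta=\beta\gamma/4$. Choose disjoint sets $Y_l\subset W_l^\delta$ with $\mu(Y_l)>R^{-c_1/2}$ for as long as possible. There are $O(R^{c_1/2})$ of them. If $Y_0$ is the complement of their union, then $(g1_{Y_0},\nu)$ satisfies \eqref{eq:H} with $\eta=c_1/2$.

Let $\nu_l$ be the restriction of $\nu$ to the complement of $W_l^{\sqrt\delta}$. By Lemma \ref{lem:plates}, $(g1_{Y_l},\nu_l)$ satisfies \eqref{eq:H} with $\eta=\beta\gamma/4$. These pairs contribute $O(R^{-c_1/2})$ in total. What remains is $\lesssim\sum_l\mu(Y_l)\nu(W_l^{\sqrt\delta})$.
\end{proof}

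The last term in Corollary \ref{cor:single} need not be summable over dyadic $R$, so we forbid some pins for each $y$. The argument follows a scheme of Orponen \cite{Orp}; see also \cite[Appendix B]{Shm}. Put $\delta_j=2^{-2^j}$.

\begin{lemma}\label{lem:forbid}
Let $\mu,\nu$ be $\alpha$-Frostman measures on the unit ball of $\R^n$, and suppose that $\nu$ vanishes on all $k$-planes. For large $j$ there are sets $F_j(y)\subset\R^n$, constant in $y$ on each part of a Borel partition with $O(4^j)$ parts, such that:
\begin{enumerate}
\item if $y\in W^{\delta_j}$ and $\nu(W^{\delta_j})\geq4^{-j}$, then $W^{\delta_j}\subset F_j(y)$;
\item $\nu\big(\bigcup_{j\geq j_0}F_j(y)\big)\to0$ as $j_0\to\infty$, for $\mu$-almost every $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta=\delta_j$, and call $W^\delta$ heavy if $\nu(W^\delta)\geq4^{-j}$. Choose heavy plates $W_1^\delta,W_2^\delta,\dots$ for as long as possible, subject to $W_l^\delta\not\subset W_{l'}^{\delta^{3/4}}$ for $l'<l$. Their pairwise intersections have $\nu$-measure $O(\delta^{\beta/4})$. By inclusion--exclusion there are $O(4^j)$ of them. Every heavy plate lies in some $W_l^{\delta^{3/4}}$.

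If $y$ lies in no $W_l^{\delta^{3/4}}$, put $F_j(y)=\varnothing$. Otherwise let $l$ be the first index with $y\in W_l^{\delta^{3/4}}$. If $y\in W_{l'}^{\delta^{3/4}}\not\subset W_l^{\delta^{1/2}}$ for some $l'$, call $y$ exceptional and put $F_j(y)=\R^n$. In the remaining case put $F_j(y)=W_l^{\delta^{1/2}}$. Then (1) holds.

By Lemma \ref{lem:plates}, the exceptional points have $\mu$-measure $O(16^j\delta_j^{\beta/4})$. So almost every $y$ is exceptional for only finitely many $j$. For the other $j$, the set $F_j(y)$ is empty or is a plate of thickness $\delta_{j-1}$ containing $y$. By (1), it either lies in $F_{j-1}(y)$ or has $\nu$-measure less than $4^{1-j}$. Thus for large $j_0$
\[
\nu\Big(\bigcup_{j\geq j_0}F_j(y)\Big)\leq\sup_W\nu(W^{\delta_{j_0-1}})+\sum_{j>j_0}4^{1-j}.
\]
The supremum tends to $0$, because the planes meeting a closed ball form a compact set and each is $\nu$-null.
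\end{proof}

We now sum over frequencies, using a decreasing sequence of sets of pairs, each a union of few products. This device also occurs in the proof of the unpinned conjecture \cite{OAI,ILLLR}.

\begin{proof}[Proof of Theorem \ref{thm:ac}]
Apply Lemma \ref{lem:forbid} to $\pi_i\mu,\pi_i\nu$, with $n=d_i$ and $\alpha=\alpha_i$, to obtain sets $F_j^i$. Fix a large $j_0$, and for $j_0\leq j\leq\infty$ let
\[
\Gamma_j=\{(x,y):x_i\notin F^i_{j'}(y_i)\text{ for all $i$ and all integers }j'\in[j_0,j]\}.
\]
Let $\mu_{j,x}$ be the restriction of $\mu$ to $\{y:(x,y)\in\Gamma_j\}$. For finite $j$, the set $\Gamma_j$ is a union of $2^{O(j^2)}$ products $X\times Y$ with disjoint sets $Y$.

Let $\gamma_*=\min_i\gamma(d_i,\alpha_i)$. For large dyadic $R$, let $j(R)$ be the largest $j$ with $\delta_j\geq2R^{-\gamma_*/2}$. Then $2^{j(R)}\sim\log R$. Choose Schwartz functions $\varphi^i$ on $\R^{d_i}$ whose Fourier transforms equal $1$ on $B(0,1)$ and vanish outside $B(0,2)$. Let $P_R$ be convolution with $\varphi^1_R\otimes\cdots\otimes\varphi_R^\ell$. We claim that
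\begin{equation}\label{eq:incr}
\int\big\|d^x_*\big((P_R-P_{R/2})\mu_{j(R),x}\big)\big\|_{L^1}\,d\nu(x)\lesssim(\log R)^{-2}.
\end{equation}

Changing one factor at a time writes $P_R-P_{R/2}$ as a sum of convolutions with kernels $\Psi^i_R$, $1\leq i\leq\ell$. Here $\Psi^i$ is a tensor product whose $i$th factor has Fourier support in $\{\frac12\leq|\xi_i|\leq2\}$. Fix a smooth product probability density $\phi$, supported in a ball about $0$ so small that $\widehat\phi\neq0$ on $\{\max_i|\xi_i|\leq2\}$. Then $\Psi^i=(\psi\otimes\psi')*\phi$. Here $\psi$ is a function on $\R^{d_i}$ as in Section \ref{sec:outline}, and $\psi'$ is a Schwartz function of the other variables $z$.

Fix $i$, put $j=j(R)$, and let $X\times Y$ be one of the products in $\Gamma_j$. Set $g=\phi_R*(\mu|_Y)$ and $g_z=g(\cdot,z)$ for $z\in[-1,1]^{d-d_i}$. Then $0\leq g\lesssim R^b=R^{d_i-\alpha_i}$, and $\int g_z\,dz$ is a mollification of $\pi_i(\mu|_Y)$. So $(g,\pi_i(\nu|_X))$ is admissible once $dz$ is normalized. Convolution and pushforward in the variables $z$ are bounded on $L^1$, and hence
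\[
\int_X\|d^x_*(\Psi^i_R*\mu|_Y)\|_{L^1}\,d\nu(x)\lesssim I_R(g,\pi_i(\nu|_X)).
\]
If $W$ occurs in the supremum in Corollary \ref{cor:single}, then $W^{\delta_j}$ contains $y_i$ for some $y\in Y$. Lemma \ref{lem:forbid}(1) then gives $\pi_i(\nu|_X)(W^{\delta_j})\leq4^{-j}$. The last display is therefore $O(R^{-c}+4^{-j}\mu(Y))$. Summing over $i$ and the $R^{o(1)}$ products proves \eqref{eq:incr}.

Let $f_{R,x}=d^x_*(P_R\mu_{j(R),x})$. The measures $\mu_{j,x}$ decrease in $j$, so
\[
\sum_R\|P_{R/2}(\mu_{j(R),x}-\mu_{j(R/2),x})\|_{L^1}\lesssim1.
\]
With \eqref{eq:incr}, this shows that $f_{R,x}$ converges in $L^1(\R^\ell)$ for $\nu$-almost every $x$. It also converges weakly to $d^x_*\mu_{\infty,x}$, which is thus absolutely continuous. Finally, $\nu\times\mu(\Gamma_\infty^c)\to0$ as $j_0\to\infty$ by Lemma \ref{lem:forbid}(2). So the singular part of $d^x_*\mu$ vanishes for $\nu$-almost every $x$.
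\end{proof}

\section{An incidence theorem for rich tubes}\label{sec:inc}

Let $1\leq s\leq q$ be integers, $(Y,\lambda)$ a probability space, and $\omega:Y\to S^q$ a measurable map. We call $\omega$ \emph{$s$-spread} if
\begin{enumerate}
\item[(S1)] $\lambda\{\omega\in B(\omega_0,\delta)\}\leq R^{o(1)}\delta^{s-o(1)}$ for all $\omega_0$ and all $\delta\leq1$;
\item[(S2)] for each fixed $\epsilon>0$, the supremum of $\lambda\{\dist(\omega,H)\leq R^{-\epsilon}\}$ over linear hyperplanes $H$ is negligible.
\end{enumerate}
Both properties survive conditioning on a set of measure $\gtrapprox1$. Throughout this section $m=q+1-s$.

\begin{theorem}\label{thm:inc}
Let $\omega$ be $s$-spread, $1\leq D\leq R$, $L\geq1$ and $K>0$. Let $A_0\subset A\subset\mathbb Z^{q+1}$ be nonempty finite sets with $|A|\leq L|A_0|$. Write $p\sim_yp'$ if
\[
|p-p'|\geq D/L\quad\text{and}\quad\dist(p-p',\R\omega(y))\leq L.
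\]
Suppose that for a proportion $\gtrapprox1$ of the pairs $(p,y)\in A_0\times Y$ there are at least $K$ points $p'\in A$ with $p\sim_yp'$. Then
\[
K^mD^s\lessapprox L^{O(1)}|A|,
\]
where the exponent of $L$ depends only on $q$.
\end{theorem}

Counting the tubes through one point gives this bound with $K$ in place of $K^m$. To gain the other factors we make the same count modulo the span of $m-1$ directions. We use the following result. It is \cite[Theorem 1.13]{Ren} in the case where $\varepsilon=1$ and there are no concentrated plates.

\begin{theorem}[Ren]\label{thm:ren}
Let $1\leq s\leq q-1$ be an integer and $s-1<\sigma<\sigma'\leq s$. There are $N,K_0\geq1$ such that the following holds for $r_0\leq1$ and $K\geq K_0$. Let $\lambda_1,\lambda_2$ be $\sigma'$-Frostman measures with constant $1$ and mass at most $1$, with $\sim1$-separated supports in the unit ball of $\R^q$. Suppose that the $r_0$-neighborhood of every $s$-plane has $(\lambda_1+\lambda_2)$-measure less than $K^{-1}$. Then there is a set $\cB$ with $\lambda_1\times\lambda_2(\cB)\lesssim K^{-1}$ such that
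\[
\lambda_2\{y\in T:(x,y)\notin\cB\}\lesssim(K/r_0)^Nr^\sigma
\]
for every $x\in\operatorname{supp}\lambda_1$ and every $r$-tube $T$ through $x$.
\end{theorem}

\begin{lemma}\label{lem:radial}
Let $\lambda'$ be the law of an $s$-spread map, where $s\leq q-1$, and fix $\epsilon\in(0,1)$. There is $\cB_\epsilon\subset S^q\times S^q$ of negligible $\lambda'\times\lambda'$-measure such that, for large $R$,
\[
\lambda'\{\omega:\dist(\omega,U)\leq\delta,\ (\omega_1,\omega)\notin\cB_\epsilon\}\leq R^\epsilon\delta^{s-\epsilon}
\]
for all $\omega_1\in S^q$, all two-dimensional subspaces $U\ni\omega_1$, and all $\delta\leq1$.
\end{lemma}

\begin{proof}
Take $\sigma=s-\epsilon$, $\sigma'=s-\epsilon/2$ and $r_0=R^{-\epsilon/(4N)}$. By (S2) we can choose $K=R^c$, with $0<c\leq\epsilon/(4N)$, so that $O(r_0)$-neighborhoods of linear hyperplanes have measure $o(K^{-1})$. Let $c'=c/(4q)$, and cut $S^q$ into $O(R^{qc'})$ pieces of diameter at most $R^{-c'}$. Put into $\cB_\epsilon$ all products $P_1\times P_2$ of pieces with $\dist(P_1,P_2\cup-P_2)\leq R^{-c'}$. Their union is negligible by (S1).

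For any other pair of pieces, choose a linear hyperplane at distance $\gtrsim1$ from both. Project centrally onto a parallel hyperplane at unit distance. This sends subspaces to affine planes. A similarity, with ratio $\gtrsim1$ and $\lesssim R^{c'}$, then places the two images in the unit ball of $\R^q$ at distance $\sim1$. After division by a factor $R^{o(1)}$, the images of $\lambda'|_{P_1}$ and $\lambda'|_{P_2}$ satisfy the hypotheses of Theorem \ref{thm:ren}. Add the resulting exceptional set to $\cB_\epsilon$. Add also the null set of pairs with $\omega_1\in P_1\setminus\operatorname{supp}(\lambda'|_{P_1})$.

The added sets have total measure $\lessapprox R^{2qc'-c}=R^{-c/2}$. The points of $P_2$ within $\delta$ of $U$ are mapped into an $O(R^{c'}\delta)$-tube through the image of $\omega_1$. Summing over $P_2$ bounds the measure in the lemma by $R^{o(1)+qc'+\epsilon/2}(R^{c'}\delta)^\sigma\leq R^\epsilon\delta^\sigma$.
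\end{proof}

We now iterate. Bright--Ortiz--Zakharov \cite{BOZ} iterated Ren's theorem in this way to obtain thin planes. We need a version that works inside any set of tuples of measure $\gtrapprox1$.

\begin{lemma}\label{lem:thin}
Let $\omega$ be $s$-spread, and let $\cA\subset Y^m$ have measure $\gtrapprox1$. There are $y_1,\dots,y_{m-1}\in Y$ and $F\subset Y$ with $\lambda(F)\gtrapprox1$ such that, writing $\omega_i=\omega(y_i)$:
\begin{enumerate}
\item $(y_1,\dots,y_{m-1},y)\in\cA$ and $|\omega_1\wedge\dots\wedge\omega_{m-1}\wedge\omega(y)|\gtrapprox1$ for $y\in F$;
\item $\lambda\{y\in F:\dist(\omega(y),U)\leq\delta\}\leq R^{o(1)}\delta^{s-o(1)}$ for all $\delta\leq1$ and all $m$-dimensional subspaces $U$ containing $\omega_1,\dots,\omega_{m-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (S2) and the diagonal remark, we may assume that the wedge product of the $m$ directions has size $\gtrapprox1$ throughout $\cA$. We induct on $m$, with $s$ fixed. If $m=1$, take $F=\cA$ and use (S1).

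Let $m\geq2$. By Lemma \ref{lem:radial} and the diagonal remark, we may assume that $(\omega(y_1),\omega(y_i))\notin\cB_\epsilon$ on $\cA$ for all $i\geq2$, where $\epsilon=o(1)$. Fix $y_1$ whose section $\cA'\subset Y^{m-1}$ has measure $\gtrapprox1$. Let
\[
Y'=\{y:(\omega_1,\omega(y))\notin\cB_\epsilon,\ \omega(y)\neq\pm\omega_1\}.
\]
Then $\cA'\subset(Y')^{m-1}$, so $\lambda(Y')\gtrapprox1$. For $y\in Y'$, let $\omega'(y)$ be the normalized projection of $\omega(y)$ to $\omega_1^\perp$. Every subspace $U'\subset\omega_1^\perp$ satisfies
\[
\dist(\omega,U'+\R\omega_1)=|\omega_1\wedge\omega|\,\dist(\omega',U').
\]
So $\omega'$ is $s$-spread on $Y'$, with values in $S^{q-1}$: (S1) follows from Lemma \ref{lem:radial}, and (S2) is inherited from $\omega$. Apply the induction hypothesis to $\omega'$ and $\cA'$. Since $|\omega_1\wedge\omega|\gtrapprox1$ on the resulting set $F$, the same identity gives (2) for $\omega$.
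\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inc}]
Let $A_y$ be the set of $p\in A_0$ with $p\sim_yp'$ for at least $K$ points $p'\in A$. By H\"older's inequality, the mean of $|A_{y_1}\cap\dots\cap A_{y_m}|$ is $\gtrapprox|A_0|$. So there is $a\gtrapprox1$ such that the set $\cA$ of tuples for which this intersection has at least $2a|A_0|$ points has measure $\gtrapprox1$. Apply Lemma \ref{lem:thin}. Let $V$ be the span of $\omega_1,\dots,\omega_{m-1}$, and let $A'=A_0\cap\bigcap_{i<m}A_{y_i}$.

Complete $\omega_1,\dots,\omega_{m-1}$ to a basis by an orthonormal basis of $V^\perp$. Label each point by the integer parts of its coordinates in this basis. Each label belongs to $\lessapprox1$ lattice points. A \emph{row} is a class of points whose labels agree outside one given entry $i<m$. A \emph{slice} is a class whose labels agree outside the first $m-1$ entries.

A row that meets $A'$ has at least $K$ points of $A$ within $O(L)$ of its axis. Each point of $A$ is this close to $\lessapprox L^{O(1)}$ rows. Hence $\lessapprox L^{O(1)}|A_0|/K$ rows meet $A'$. Choose $K_1\gtrapprox L^{-O(1)}K$ so that $K_1$ times the number of these rows is at most $a|A_0|$. Starting from $A'$, repeatedly empty any row that contains fewer than $K_1$ remaining points. The final set $A''$ satisfies $|A'\setminus A''|\leq a|A_0|$. Every row meeting $A''$ contains $\gtrapprox K_1$ labels of points of $A''$. Varying the entries one at a time, we find that
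\begin{equation}\label{eq:slice}
\text{every slice meeting $A''$ contains $\gtrapprox K_1^{m-1}$ points of $A''$.}
\end{equation}

For $y\in F$ we have $|A''\cap A_y|\geq a|A_0|$. Hence some $p'\in A$ satisfies
\[
\int_F\#\{p\in A'':p\sim_yp'\}\,d\lambda(y)\gtrapprox K/L .
\]
A slice lies within $O(1)$ of a plane $p_0+V$. For $y\in F$ it contains $\lessapprox L^{O(1)}$ points with $p\sim_yp'$, because $\dist(\omega(y),V)\gtrapprox1$. If it contains one, then $\omega(y)$ is within $O(L^2/D)$ of $V+\R(p_0-p')$. By Lemma \ref{lem:thin}(2), the slice contributes $\lessapprox L^{O(1)}D^{-s}$ to the integral. So $\gtrapprox L^{-O(1)}KD^s$ slices meet $A''$, and \eqref{eq:slice} completes the proof.
\end{proof}

\section{Step 2: planks, cells and typical pairs}\label{sec:cells}

We begin the proof of Proposition \ref{prop:single}. Let $\gamma$ be small, depending on $n$ and $\alpha$. Fix $\epsilon\leq\gamma^2$ with $1/\epsilon\in\mathbb N$. Implied constants in exponents will depend only on $n$. Suppose that the proposition fails for some $\eta$. Then there are admissible pairs satisfying \eqref{eq:H}, at a sequence of scales $R\to\infty$, with
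\begin{equation}\label{eq:contra}
I_R(g,\nu)\gtrapprox1.
\end{equation}
Restricting $\nu$ to a set of pins, or $g$ to a set of pairs $(y,z)$, preserves admissibility and \eqref{eq:H}. We make several such restrictions that also preserve \eqref{eq:contra}, without changing notation. From now on subscripts on $x$ and $y$ denote scalar coordinates.

\subsection{A minimal convex body}

By pigeonholing, each of $\mu,\nu$ may be assumed to live in a cube of side $1/\log R$. By duality there are functions $\phi_{x,z}$ with $|\phi_{x,z}|\leq1$ such that $I_R(g,\nu)=\iint F(y,z)g_z(y)\,dy\,dz$, where
\[
F(y,z)=\operatorname{Re}\iint\psi_R(y'-y)\phi_{x,z}(|x-y'|)\,dy'\,d\nu(x)=O(1).
\]
Restrict $g$ to the set where $F\geq I_R(g,\nu)/(2|\mu|)$. Afterwards $|\mu|\gtrapprox1$, and $I_R(g1_B,\nu)\gtrapprox\mu(B)$ for every Borel set $B$.

Consider all subsequences, and all choices of convex bodies $B$ in the cube of $\mu$, such that $\mu(B)\gtrapprox1$ and $\log_R|B|$ converges. The limits are at least $\alpha-n$, by the bound on $g$. A diagonal argument shows that their infimum is attained. Pass to a subsequence and bodies $B$ attaining it, and restrict $g$ to $B$. By minimality, for every fixed $\epsilon'>0$,
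\begin{equation}\label{eq:minimal}
\sup\{\mu(B'):B'\subset B\text{ convex},\ |B'|\leq R^{-\epsilon'}|B|\}\quad\text{is negligible}.
\end{equation}

We will not change $g$ again. Restrict $\nu$ to the pins at which $\int\|d^x_*(\psi_R*g_z)\|_{L^1}\,dz$ is at least half its $\nu$-average. Then \eqref{eq:contra} survives every further restriction of $\nu$ to a set of measure $\gtrapprox1$.

\subsection{Planks}

By John's theorem, $y_0+B^\circ\subset B\subset y_0+nB^\circ$ for an ellipsoid $B^\circ$ centered at $0$. Form $B^+$ by raising all semiaxes of $B^\circ$ shorter than $R^{-1/2+\epsilon}$ to that length. Let $T$ be a linear map taking $B^+$ to the unit ball. By pigeonholing, $|T(x-y_0)|\sim\Lambda$ for all pins $x$, where $\Lambda\gtrsim\log R$. Cut the unit sphere into pieces comparable to caps of radius $1/\Lambda$. Sort the pins according to the piece containing the direction of $T(x-y_0)$, and call the classes \emph{planks}.

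Each plank $\Pi$ has its own orthonormal coordinates with origin $y_0$. The vector $e_n$ points to a chosen pin of $\Pi$, so $\Pi$ and $B$ lie in $\R e_n+O(1)B^+$. The vectors $e_1,\dots,e_{n-1}$ point along the axes of the projection of $B^+$ to $e_n^\perp$. Multiply the semiaxes of this projection by a large constant and round up to powers of two. This gives numbers
\[
R^{-1/2+\epsilon}\leq\theta_{n-1}\leq\dots\leq\theta_1=o(1).
\]
By pigeonholing, they are the same for all planks. For $x\in\Pi$, $y\in B$ and $i<n$ we have $|x_i|,|y_i|\leq\theta_i$. Also $x_n\sim1$ and $y_n=o(1)$.

For small $\xi\in\R^{n-1}$ put
\[
\omega(\xi)=\big(\xi,\sqrt{1-|\xi|^2}\big),\qquad v(\xi)=\frac{\xi}{\sqrt{1-|\xi|^2}},\qquad\Omega=\prod_{i<n}[-\theta_i,\theta_i).
\]
Define $\xi(x,y)$ by $\omega(\xi(x,y))=(x-y)/|x-y|$. Let $v(x,y)=v(\xi(x,y))$, so that $v_i(x,y)=(x_i-y_i)/(x_n-y_n)$. If the large constant is suitably chosen, then $\xi(x,y),v(x,y)\in\frac14\Omega$.

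The sets $\Omega_\Pi=\pm\omega(2\Omega)\subset S^{n-1}$ have bounded overlap as $\Pi$ varies. Indeed, a point of $\omega(2\Omega)$ has the form $ae_n+w$ with $a\sim1$ and $w\in O(1)B^+$. The direction of its image under $T$ is therefore within $O(1/\Lambda)$ of that of $Te_n$.

The next lemma is the only place where \eqref{eq:H} is used.

\begin{lemma}\label{lem:wide}
For large $R$ we have $\theta_k\geq R^{-2\gamma}$.
\end{lemma}

\begin{proof}
Otherwise $B\cup\Pi\subset W_\Pi^\delta$ for every plank, where $\delta\sim R^{-2\gamma}$ and $W_\Pi=y_0+\operatorname{span}(e_1,\dots,e_{k-1},e_n)$. Since $\mu(B)\gtrapprox1$, Lemma \ref{lem:plates} gives $W_{\Pi'}^\delta\subset W_\Pi^{R^{-\gamma}}$ for all $\Pi,\Pi'$. One plate of thickness $R^{-\gamma}$ then carries both $\mu$ and $\nu$, contrary to \eqref{eq:H}.
\end{proof}

\subsection{Cells}

A \emph{level} is a number $t\in\{0,\epsilon,2\epsilon,\dots,1\}$. Let $\rho_t$ be the largest power of two not exceeding $R^t$, and put
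\[
w_i(t)=\max(\rho_t\theta_i,\theta_i^{-1})\geq\rho_t^{1/2}\qquad(i<n).
\]
A \emph{$t$-cell} $Q$ is the set of pins $x$ of a plank for which $Rx$ lies in a given dyadic box of dimensions $w_1(t)\times\dots\times w_{n-1}(t)\times\rho_t$. Let $\zeta_Q$ be the center of that box, and let $Q_t(x)$ be the $t$-cell containing $x$. The cells are nested and grow with $t$.

There are $R^{O(1)}$ cells. We apply dyadic pigeonholing to their measures one level at a time, starting from $t=0$, and discard whole cells. Afterwards every remaining $t$-cell has measure between $M_t$ and $2M_t$, for certain numbers $M_t$. Only the remaining cells are counted below. Define
\[
\cE_t=M_t\prod_{i<n}\min(\theta_i,\rho_t^{-1/2}).
\]
A $t$-cell is covered by $O(\prod_i\max(1,(\theta_i\rho_t)^{-1}))$ balls of radius $\rho_t/R$. For $t<u$, a $u$-cell contains $O(R^{n(u-t)})$ cells of level $t$. Therefore
\begin{equation}\label{eq:Ebounds}
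\cE_t\lesssim R^{-\alpha}\rho_t^{\alpha-\frac{n-1}2},\qquad\cE_u\lesssim R^{n(u-t)}\cE_t .
\end{equation}

Let $t<u$ be levels, $Q$ a $t$-cell, $v\in\R^{n-1}$ and $L\geq1$. Let $N^L_{t,u}(Q,v)$ count the $t$-cells $Q'$ of the same plank for which $\zeta=\zeta_{Q'}-\zeta_Q$ satisfies
\begin{equation}\label{eq:tube}
\rho_{u-\epsilon}\leq|\zeta_n|<\rho_u,\qquad|\zeta_i-\zeta_nv_i|\leq L\Big(w_i(t)+\frac{\rho_u}{w_i(t)}\Big)\quad(i<n).
\end{equation}
The quantity that will arise from Schur's test is
\[
S^L_{t,u}(Q,v)=N^L_{t,u}(Q,v)\prod_{i<n}\min(1,w_i(t)\rho_u^{-1/2}).
\]
Call a level $t$ \emph{regular} if $10\gamma\leq t\leq1-2\gamma$ and $|t-2\log_R\theta_i^{-1}|\geq2\gamma$ for all $i$. Passing to a subsequence, we assume that the set of regular levels does not depend on $R$. Put $\kappa=\frac2{J+1}$ and
\[
\cS_{t,u}=\begin{cases}\max(1,\cE_u/\cE_t)^\kappa,&\text{if $t$ is regular and }u\leq t+\gamma,\\ \max(1,\cE_u/\cE_t),&\text{otherwise}.\end{cases}
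\]

\begin{lemma}\label{lem:typical}
There is $C_1=C_1(n)$ such that all pairs $(x,y)$ outside a set of negligible $\nu\times\mu$-measure satisfy
\begin{equation}\label{eq:typical}
S_{t,u}^{R^{4\epsilon}}(Q_t(x),v(x,y))\leq R^{C_1\epsilon}\cS_{t,u}\quad\text{for all levels }t<u.
\end{equation}
\end{lemma}

Pairs satisfying \eqref{eq:typical} will be called \emph{typical}.

\subsection{Proof of Lemma \ref{lem:typical}}

Let $s_0=\lfloor n/2\rfloor$, so that $\frac{n-1}2\leq s_0<\alpha$. We use Orponen's radial projection theorem \cite{Orp} in the following form, which is the case $\ell=1$ of \cite[Theorem 4.5]{DOZ}.

\begin{theorem}\label{thm:orp}
Let $1\leq s_0\leq n-1$ be an integer and $\alpha>s_0$. There is $p>1$ such that the following holds. Let $\mu,\nu$ be $\alpha$-Frostman with constant $C_0$, with disjoint supports in the unit ball. Let $G'$ be the set of $(s_0+1)$-dimensional subspaces $V$ on which the supports have disjoint orthogonal projections. Let $h_{V,x}$ be the radial projection of $\pi_V\mu$ from $\pi_Vx$. Then
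\[
\int_{G'}\Big(\int\|h_{V,x}\|^p_{L^p(S^{s_0})}\,d\nu(x)\Big)^{1/p}dV\lesssim_{C_0}1.
\]
\end{theorem}

Call $(x,y)$ \emph{$A$-thin} if $\mu\{y':|v(x,y')-v(x,y)|\leq r\}\leq Ar^{s_0}$ for all $r>0$. Our measures live in small separated cubes. So we can fix $V$ such that $|\pi_V(x-y)|\gtrsim1$ on their supports and $\int\|h_{V,x}\|_p^p\,d\nu\lesssim1$. If $(x,y)$ is not $A$-thin, the Hardy--Littlewood maximal function of $h_{V,x}$ is $\gtrsim A$ at the image of $y$. By the maximal theorem,
\begin{equation}\label{eq:thinpairs}
\nu\times\mu\{(x,y)\text{ not $A$-thin}\}\lesssim A^{1-p}.
\end{equation}

Fix $t<u$, and write $w_i=w_i(t)$ and $D=\rho_u/\rho_t$. If $v\in\Omega$ and $L=R^{4\epsilon}$, then \eqref{eq:tube} implies $|\zeta_i|\lesssim R^{4\epsilon}w_i(u)$ and $|\zeta_n|<\rho_u$. So the cells counted in \eqref{eq:typical} lie in an $O(R^{4\epsilon})$-dilate of the box of $Q_u(x)$. Call the $t$-cells of the plank in this dilate the \emph{neighbors} of $Q_u(x)$. There are at most $R^{O(\epsilon)}M_u/M_t$ of them.

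\subsubsection*{Steps of any length}
For a fixed neighbor, \eqref{eq:tube} confines $v\in\Omega$ to a box with sides $R^{O(\epsilon)}r_i$, where
\[
r_i=\min(\theta_i,\ w_i/\rho_u+1/w_i).
\]
Cover this box by balls of radius $r=\max(D^{-1},\rho_t^{-1})$. For fixed $x$, the set of $y$ such that $(x,y)$ is $R^\epsilon$-thin and $v(x,y)$ lies in a given ball has measure $\lesssim R^\epsilon r^{(n-1)/2}$. So the integral of the left side of \eqref{eq:typical} over the $y$ for which $(x,y)$ is $R^\epsilon$-thin is at most
\[
R^{O(\epsilon)}\frac{M_u}{M_t}\prod_{i<n}f_i,\qquad f_i=\max(r^{1/2},r_ir^{-1/2})\min(1,w_i\rho_u^{-1/2}).
\]
We claim that
\begin{equation}\label{eq:fi}
f_i\leq2\,\frac{\min(\theta_i,\rho_u^{-1/2})}{\min(\theta_i,\rho_t^{-1/2})}.
\end{equation}
If $\theta_i\leq\rho_t^{-1/2}$, then $w_i=\theta_i^{-1}$ and the fraction equals $\min(1,w_i\rho_u^{-1/2})$. Also $r\leq1$ and $r_ir^{-1/2}\leq\theta_i\rho_t^{1/2}\leq1$, so \eqref{eq:fi} holds. If $\theta_i>\rho_t^{-1/2}$, then $w_i\leq\rho_t$ and the fraction equals $D^{-1/2}$. In this case
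\begin{align*}
r^{1/2}\min(1,w_i\rho_u^{-1/2})&\leq D^{-1/2},\\
r_ir^{-1/2}\min(1,w_i\rho_u^{-1/2})&\leq(D^{-1}+\rho_u^{-1/2})\min(D,\rho_t)^{1/2}\leq2D^{-1/2}.
\end{align*}
This proves \eqref{eq:fi}, so the integral is at most $R^{O(\epsilon)}\cE_u/\cE_t$. Markov's inequality and \eqref{eq:thinpairs} give the required bound in the second case of the definition of $\cS_{t,u}$.

\subsubsection*{Short steps}
Now let $t$ be regular and $u\leq t+\gamma$, so that $D\leq2R^\gamma$. Put $K=R^{C_1\epsilon}\cS_{t,u}$. Suppose that, along a subsequence, the pairs violating \eqref{eq:typical} for $t,u$ have measure $\gtrapprox1$.

Let $q$ be the number of indices with $2\log_R\theta_i^{-1}<t$. We may take it independent of $R$, and Lemma \ref{lem:wide} gives $q\geq k$. By regularity,
\[
w_i=\rho_t\theta_i\quad(i\leq q),\qquad w_i=w_i(u)=\theta_i^{-1}\geq D\quad(i>q),
\]
and $w_i^2\geq\rho_u$ for all $i$. In particular $S^L_{t,u}=N^L_{t,u}$ and
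\begin{equation}\label{eq:ratio}
\cE_u/\cE_t=D^{-q/2}M_u/M_t .
\end{equation}

Sample $x$ and $y$ independently from the normalized measures $\nu$ and $\mu$. Then sample $x^0$ from $\nu$ conditioned on $Q_u(x)$. By \eqref{eq:thinpairs} and the diagonal remark, with probability $\gtrapprox1$ the pair $(x,y)$ violates \eqref{eq:typical} for $t,u$, and $(x^0,y)$ is $R^{o(1)}$-thin. Fix $x^0$ for which the conditional probability of this event is $\gtrapprox1$. Let $Y$ be the set of $y$ for which $(x^0,y)$ is thin in this sense. Then $\mu(Y)\gtrapprox1$.

Let $y$ have the law of $\mu$ conditioned on $Y$, and let $h$ be independent and uniform in $B(0,1/D)\subset\R^q$. Put
\[
\bar v=\big(v_i(x^0,y)/\theta_i\big)_{i\leq q}+h,\qquad s=\lceil q/2\rceil\leq\min(q,s_0).
\]
We claim that the direction of $(\bar v,1)$ is $s$-spread.

If $\bar v$ lies in a ball of radius $\delta\geq1/D$, then $v(x^0,y)$ lies in a ball of radius $O(\delta)$, because $\theta_i\leq1/D$ for $i>q$. By thinness this has probability $\lessapprox\delta^s$. For $\delta<1/D$, averaging in $h$ gives the bound $\lessapprox D^{-s}(D\delta)^q\leq\delta^s$. This proves (S1).

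For (S2), fix $h$ and a linear hyperplane. The vector $\bar v$ is bounded. So the set of $y$ for which the direction is within $R^{-\epsilon'}$ of the hyperplane is contained in a slab
\[
\Big|\sum_{i\leq q}a_i\frac{x^0_i-y_i}{\theta_i}-a_0(x_n^0-y_n)\Big|\lesssim R^{-\epsilon'},\qquad\sum_{i=1}^qa_i^2=1,\quad a_0=O(1).
\]
By the definition of the $\theta_i$, the function $\sum_{i\leq q} a_iy_i/\theta_i$ has oscillation $\gtrsim1$ on $B^+$. The same holds on $B^\circ$, since $B^+\subset B^\circ+B(0,R^{-1/2+\epsilon})$ and $\theta_q\geq R^{-1/2+2\gamma}$. Also $y_n=o(1)$ on $B$. The slab therefore occupies a fraction $O(R^{-\epsilon'})$ of the volume of $B$, and \eqref{eq:minimal} proves (S2).

Map each neighbor $Q$ of $Q_u(x^0)$ to
\[
(\zeta_{Q,1}/w_1,\dots,\zeta_{Q,q}/w_q,\ \zeta_{Q,n}/\rho_t),
\]
which lies in a fixed translate of $\mathbb Z^{q+1}$. This map is at most $R^{O(\epsilon)}$-to-one, and it is injective on the $t$-cells inside $Q_u(x^0)$. Let $A$ be its image, and $A_0$ the image of those cells. Then $|A_0|\sim M_u/M_t$ and $|A|\leq R^{O(\epsilon)}|A_0|$. For $x\in Q_u(x^0)$ and $i\leq q$ we have
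\[
|v_i(x,y)-v_i(x^0,y)|/\theta_i\lesssim\rho_u/R\lesssim1/D,
\]
since $u\leq1-\gamma$. So \eqref{eq:tube} with $v=v(x,y)$ implies the relation in Theorem \ref{thm:inc} for the direction of $(\bar v,1)$, with $L=R^{O(\epsilon)}$. All $t$-cells have comparable measure, so that theorem applies with $R^{-O(\epsilon)}K$ in place of $K$. It gives
\[
K^{q+1-s}D^s\leq R^{O(\epsilon)}M_u/M_t.
\]
Moreover $K\leq R^{O(\epsilon)}D$, since \eqref{eq:tube} has at most that many solutions. As $s\geq q/2$, these two bounds and \eqref{eq:ratio} yield
\[
K^{(q+2)/2}\leq R^{O(\epsilon)}\cE_u/\cE_t .
\]
But $\frac2{q+2}\leq\frac2{k+2}=\kappa$. This contradicts the definition of $K$ if $C_1$ is large, and Lemma \ref{lem:typical} is proved.\qed

\section{Step 3: the $L^2$ estimate and proof of Proposition \ref{prop:single}}\label{sec:L2}

\subsection{Choice of scales}

Put $\cE_*=\max_t\cE_t$.

\begin{lemma}\label{lem:scales}
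There are levels $0=t_0<t_1<\dots<t_P=1$ with $P\lesssim1/\gamma$ such that the numbers $\cS_p=\max_{t_p<u\leq t_{p+1}}\cS_{t_p,u}$ satisfy
\[
\prod_{p<P}\cS_p\leq R^{O(\gamma)}(\cE_*/\cE_0)^\kappa.
\]
\end{lemma}

\begin{proof}
Call $t$ a record if $\cE_t\geq\cE_{t'}$ for all $t'\leq t$. Suppose that $t_p<1$ is a record. If $(t_p,t_p+\gamma]$ contains a record, let $t_{p+1}$ be the last one, and call the step short. Otherwise let $t_{p+1}$ be the next record, or $1$ if there is none, and call the step long. Then $t_{p+2}>t_p+\gamma$ unless $t_{p+2}=1$. So $P\lesssim1/\gamma$, and only $O(1)$ of the $t_p$ fail to be regular.

In a long step, $\cE_u\leq\cE_{t_p}$ for $u<t_{p+1}$. Hence $\cS_p\leq R^{O(\epsilon)}$ by \eqref{eq:Ebounds}. A short step from an irregular level has $\cS_p\leq R^{O(\gamma)}$. A short step from a regular level has $\cS_p=(\cE_{t_{p+1}}/\cE_{t_p})^\kappa$. The values at records are nondecreasing, so these last factors have product at most $(\cE_*/\cE_0)^\kappa$. Since $\epsilon\leq\gamma^2$, the lemma follows.
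\end{proof}

\subsection{The bad part}

Let $\varsigma\sim R^{-\epsilon}$ be a power of two. A \emph{$p$-cap} is a dyadic box $\tau\subset\Omega$ with sides $\varsigma/w_i(t_p)$. Its center is denoted by $\xi_\tau$. The caps are nested and shrink as $p$ grows. On $3\Omega$ we have $\partial_iv_i=O(1)$, and $\partial_jv_i=O(\theta_i\theta_j)$ for $j\neq i$. Also $\theta_i\theta_j/w_j(t)\leq\theta_i/\rho_t\leq1/w_i(t)$. Hence
\begin{equation}\label{eq:vcap}
|v_i(\xi)-v_i(\xi_\tau)|\lesssim1/w_i(t_p)\qquad(\xi\in2\tau).
\end{equation}

For $p<P$ and a $t_p$-cell $Q$, let $G_Q$ be the union of the $p$-caps $\tau$ such that
\begin{equation}\label{eq:good}
S^{R^{3\epsilon}}_{t_p,u}(Q,v(\xi_\tau))\leq R^{C_1\epsilon}\cS_p\quad\text{for all levels }u\in(t_p,t_{p+1}].
\end{equation}
For a pin $x$ put $\chi_x^p=\prod_{p'<p}1_{G_{Q_{t_{p'}}(x)}}$. Let $\phi$ be a smooth probability density adapted to $B(0,R^{-1/2})\subset\R^{n-1}$ and supported there. In the coordinates of the plank $\Pi\ni x$, define
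\[
m_x(\pm\omega(\xi))=\int\chi_x^P(\xi-h)\phi(h)\,dh .
\]
This is a smooth function on the sphere, supported in $\Omega_\Pi$. Its derivatives of order $j$ are $O(R^{j/2})$. Extend it homogeneously of degree zero. Define the \emph{good part} $f_{x,z}$ of $\psi_R*g_z$ by
\[
\widehat{f_{x,z}}=m_x\widehat{\psi_R}\,\widehat{g_z}.
\]

\begin{lemma}\label{lem:bad}
Up to a negligible error,
\[
I_R(g,\nu)\leq\iint\|d^x_*f_{x,z}\|_{L^1[0,3]}\,dz\,d\nu(x).
\]
\end{lemma}

\begin{proof}
Let $(x,y)$ be typical and $|\xi-\xi(x,y)|\leq\frac12R^{-1/2+\epsilon}$. Then $\xi\in\Omega$. Let $\tau$ be the $p$-cap containing $\xi$, and write $w_i=w_i(t_p)$. We have $\rho_uR^{-1/2}\leq\rho_u^{1/2}\leq w_i+\rho_u/w_i$. With \eqref{eq:vcap}, this gives
\[
\rho_u|v_i(\xi_\tau)-v_i(x,y)|\lesssim R^\epsilon(w_i+\rho_u/w_i).
\]
So \eqref{eq:typical} implies \eqref{eq:good} for $Q=Q_{t_p}(x)$, and $\chi_x^P(\xi)=1$. Consequently $m_x=1$ within distance $\frac14R^{-1/2+\epsilon}$ of $\pm(x-y)/|x-y|$.

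The rest is the argument of \cite[Section 3]{GIOW}. Split $(1-m_x)\widehat{\psi_R}$ smoothly into sectors of aperture $R^{-1/2}$. The inverse Fourier transform $\Psi$ of each piece is $O(R^{(n+1)/2})$, and it decays rapidly off a box of dimensions $R^{-1}\times R^{-1/2}\times\dots\times R^{-1/2}$. So its $L^1$ norm is $O(1)$, and is $\RD$ outside the unit ball. If $\sigma$ denotes surface measure on $S^{n-1}$, then
\[
d^x_*(\Psi(\cdot-y))(t)=t^{n-1}\int_0^\infty\widehat\sigma(tr)\int\widehat\Psi(r\omega)\,e(r(x-y)\cdot\omega)\,d\sigma(\omega)\,r^{n-1}dr.
\]
Suppose that the sector makes an angle $\gtrsim R^{-1/2+\epsilon'}$ with $\pm(x-y)$, for a fixed $\epsilon'>0$. Then the phase has spherical gradient $\gtrsim R^{1/2+\epsilon'}$ and higher derivatives $O(R)$. Integration by parts shows that the inner integral is $\RD$. There are $R^{O(\epsilon')}$ other sectors.

The sum over sectors of $\|d^x_*(\Psi(\cdot-y))\|_{L^1}$ is thus $\lessapprox1$ for all pairs, and is $\RD$ for typical pairs. Integrate against $g_z(y)\,dy\,dz\,d\nu(x)$. By Lemma \ref{lem:typical}, the contribution of $\psi_R*g_z-f_{x,z}$ to $I_R(g,\nu)$ is negligible. The same kernel decay shows that $d^x_*f_{x,z}$ contributes $\RD$ on $(3,\infty)$.
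\end{proof}

\subsection{The good part}

\begin{lemma}\label{lem:L2}
For every plank $\Pi$, every $r\in[R/2,2R]$ and every $f\in L^2(S^{n-1})$,
\[
\int_\Pi\Big|\int f(\omega)m_x(\omega)e(rx\cdot\omega)\,d\sigma(\omega)\Big|^2d\nu(x)\leq R^{O(\gamma)}\cE_0^{1-\kappa}\cE_*^\kappa\,\|f\|^2_{L^2(\Omega_\Pi)}.
\]
\end{lemma}

\begin{proof}
We work in the coordinates of $\Pi$. The change of origin only modulates $f$. Allowing $r$ to be negative, we may consider just the half $\omega(2\Omega)$ of $\Omega_\Pi$. Fix $|h|\leq R^{-1/2}$ and $a\in L^2(\nu|_\Pi)$ of norm one. For a $t_p$-cell $Q$ define
\[
H_Q(\xi)=\int_Qa(x)\chi_x^p(\xi)\,e(rx\cdot\omega(\xi+h))\,d\nu(x),\qquad\xi\in\Omega,
\]
and let $U_p=\sum_Q\|H_Q\|_{L^2(\Omega)}^2$, summed over the $t_p$-cells of $\Pi$. The plank has $O(1)$ cells of level $1$. By duality and Minkowski's inequality in $h$, it suffices to prove $U_P\leq R^{O(\gamma)}\cE_0^{1-\kappa}\cE_*^\kappa$.

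Cauchy--Schwarz gives $U_0\lesssim M_0|\Omega|\lesssim\cE_0$. We will show that for every fixed $A$,
\begin{equation}\label{eq:step}
U_{p+1}\leq R^{O(\epsilon)}\cS_pU_p+O(R^{-A}).
\end{equation}
Since $\cE_0\geq R^{-O(1)}$ and $P\epsilon\lesssim\gamma$, the lemma then follows from Lemma \ref{lem:scales}.

Fix a $t_{p+1}$-cell $Q^+$ and a $p$-cap $\tau$, and write $w_i=w_i(t_p)$. On $\tau$ we have $H_{Q^+}=\sum_{Q\in\mathcal Q}H_Q$, where $\mathcal Q$ consists of the $t_p$-cells $Q\subset Q^+$ with $\tau\subset G_Q$. For $\zeta\in\R^n$ put
\[
\Phi_\zeta(\xi)=\tfrac rR\,\zeta\cdot\omega(\xi+h),\qquad\text{so that}\qquad\partial_i\Phi_\zeta=\tfrac rR\big(\zeta_i-\zeta_nv_i(\xi+h)\big).
\]

\emph{Polynomial approximation.} The function $\chi^p_x$ is constant on $\tau$. Let $x\in Q$ and $\zeta=Rx-\zeta_Q$, and rescale $\tau$ to the unit cube. The derivatives of $\Phi_\zeta$ of order $j\geq1$ become $O(\varsigma^j)$. For $j=1$ this holds because $|\zeta_i|+|\zeta_n|\theta_i\lesssim w_i$. For $j\geq2$ it holds because $|\zeta_n|\leq\rho_{t_p}\leq\min_iw_i^2$. By Taylor's theorem, on $\tau$,
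\[
H_Q=e(\Phi_{\zeta_Q})\,p_Q+O(R^{-A'}).
\]
Here $A'$ is as large as we like, and $p_Q$ is a polynomial whose degree is bounded in terms of $A'/\epsilon$. There are $R^{O(1)}$ cells and caps, so these errors are absorbed in the last term of \eqref{eq:step}.

Expand $p_Q$ in monomials of the rescaled variable. The sum of the squared moduli of its coefficients is comparable to $|\tau|^{-1}\int_\tau|p_Q|^2$. Let $\phi_\tau\geq1_\tau$ be a smooth bump adapted to $2\tau$ and supported there, and put
\[
\mathcal K(\zeta)=|\tau|^{-1}\int\phi_\tau\,e(\Phi_\zeta)\,d\xi .
\]
Treating one monomial at a time and applying Schur's test, we obtain
\[
\int_\tau\Big|\sum_{Q\in\mathcal Q}e(\Phi_{\zeta_Q})p_Q\Big|^2\lesssim\Big(\max_{Q\in\mathcal Q}\sum_{Q'\in\mathcal Q}|\mathcal K(\zeta_{Q'}-\zeta_Q)|\Big)\sum_{Q\in\mathcal Q}\int_\tau|p_Q|^2 .
\]

\emph{The row sums.} Let $\zeta=\zeta_{Q'}-\zeta_Q$. If $\zeta_n=0$, the phase is linear, and $\mathcal K(\zeta)=\RD$ unless $|\zeta_i|\leq R^{3\epsilon}w_i$ for all $i$. These terms contribute $R^{O(\epsilon)}$.

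Otherwise $\rho_{u-\epsilon}\leq|\zeta_n|<\rho_u$ for a level $u\in(t_p,t_{p+1}]$. By \eqref{eq:vcap} and $|h|\leq R^{-1/2}$, on $2\tau$ we have
\[
\partial_i\Phi_\zeta=\tfrac rR\big(\zeta_i-\zeta_nv_i(\xi_\tau)\big)+O(w_i+\rho_u/w_i),
\]
and the higher derivatives are $O(\rho_u)$. If \eqref{eq:tube} fails for some $i$, with $v=v(\xi_\tau)$ and $L=R^{3\epsilon}$, then integration by parts in $\xi_i$ gives $\mathcal K(\zeta)=\RD$.

For the remaining terms, note that the Hessian of $\Phi_\zeta$ is definite, with eigenvalues of size $\sim|\zeta_n|$. The same is true of its restriction to any set of variables. Apply stationary phase in those variables for which $\varsigma/w_i\geq|\zeta_n|^{-1/2}$, and integrate trivially in the others. This gives
\[
|\mathcal K(\zeta)|\lesssim\prod_{i<n}\min\big(1,\varsigma^{-1}w_i|\zeta_n|^{-1/2}\big)\leq R^{O(\epsilon)}\prod_{i<n}\min(1,w_i\rho_u^{-1/2}).
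\]
By \eqref{eq:good}, each row sum is therefore at most
\[
R^{O(\epsilon)}\Big(1+\sum_{t_p<u\leq t_{p+1}}S^{R^{3\epsilon}}_{t_p,u}(Q,v(\xi_\tau))\Big)\leq R^{O(\epsilon)}\cS_p .
\]
Summing over $\tau$ and $Q^+$ proves \eqref{eq:step}.
\end{proof}

\begin{proof}[Completion of the proof of Proposition \ref{prop:single}]
Liu's identity \cite{Liu19} states that, for Schwartz functions $f$,
\[
\int_0^\infty\Big|\int f(x+t\omega)\,d\sigma\Big|^2t^{n-1}dt=\int_0^\infty\Big|\int\widehat f(r\omega)e(rx\cdot\omega)\,d\sigma\Big|^2r^{n-1}dr.
\]
It is Plancherel's theorem for the radial average of $f(x+\cdot)$. By Cauchy--Schwarz, the left side is $\gtrsim\|d^x_*f\|_{L^1[0,3]}^2$. Take $f=f_{x,z}$, integrate in $x$, and apply Lemma \ref{lem:L2} in each plank. The sets $\Omega_\Pi$ have bounded overlap, so
\[
\int\|d^x_*f_{x,z}\|^2_{L^1[0,3]}\,d\nu(x)\leq R^{O(\gamma)}\cE_0^{1-\kappa}\cE_*^\kappa\|g_z\|_2^2.
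\]
Admissibility gives $\int\|g_z\|_2^2\,dz\lesssim R^{n-\alpha}$. By \eqref{eq:Ebounds},
\[
\cE_0^{1-\kappa}\cE_*^\kappa\lesssim R^{-\alpha+\kappa(\alpha-\frac{n-1}2)}.
\]
The total exponent is
\[
n-2\alpha+\frac{2\alpha-n+1}{J+1}+O(\gamma)=\frac{1-J(2\alpha-n)}{J+1}+O(\gamma).
\]
Since $\alpha>\frac n2+\frac1{2J}$, this is negative when $\gamma$ is small in terms of $n$ and $\alpha$. Lemma \ref{lem:bad} and Cauchy--Schwarz now show that $I_R(g,\nu)$ is negligible, contrary to \eqref{eq:contra}. This proves Proposition \ref{prop:single}, and with it Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BOZ} P. Bright, A. Ortiz and D. Zakharov, \emph{A continuum Beck-type theorem for hyperplanes}, arXiv:2510.10907.

\bibitem{DORZ} X. Du, Y. Ou, K. Ren and R. Zhang, \emph{New improvement to Falconer distance set problem in higher dimensions}, arXiv:2309.04103.

\bibitem{DOZ} X. Du, Y. Ou and R. Zhang, \emph{On the multiparameter Falconer distance problem}, Trans. Amer. Math. Soc. 375 (2022); arXiv:2106.07897.

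\bibitem{Falc} K. J. Falconer, \emph{On the Hausdorff dimensions of distance sets}, Mathematika 32 (1985).

\bibitem{GLW} S. Gan, B. Liu and S. Wu, \emph{Lebesgue measure of distance sets and $L^2$ ball inflation}, arXiv:2610.05015.

\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020).

\bibitem{HIR} K. Hambrook, A. Iosevich and A. Rice, \emph{Group actions and a multi-parameter Falconer distance problem}, arXiv:1705.03871.

\bibitem{ILLLR} K. Inami, J. Li, Y. Liang, B. Liu and F. Romero Acosta, \emph{On the proof of Falconer distance conjecture}, arXiv:2611.13789.

\bibitem{KS} T. Keleti and P. Shmerkin, \emph{New bounds on the dimensions of planar distance sets}, Geom. Funct. Anal. 29 (2019).

\bibitem{Liu19} B. Liu, \emph{An $L^2$-identity and pinned distance problem}, Geom. Funct. Anal. 29 (2019).

\bibitem{Liu26} B. Liu, \emph{Lebesgue measure of distance sets with regular pins and multi-scale Mizohata--Takeuchi-type estimates}, preprint, 2026.

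\bibitem{Mat} P. Mattila, \emph{Spherical averages of Fourier transforms of measures with finite energy; dimensions of intersections and distance sets}, Mathematika 34 (1987).

\bibitem{OAI} OpenAI, \emph{The Falconer distance conjecture in all dimensions}, preprint, 2026, github.com/openai/math.

\bibitem{Orp} T. Orponen, \emph{On the dimension and smoothness of radial projections}, Anal. PDE 12 (2019).

\bibitem{Ren} K. Ren, \emph{Discretized radial projections in $\mathbb R^d$}, arXiv:2309.04097.

\bibitem{Shm} P. Shmerkin, \emph{A non-linear version of Bourgain's projection theorem}, J. Eur. Math. Soc. 25 (2023).

\end{thebibliography}

\end{document}
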